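\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[numbers]{natbib}

\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\argmin}{argmin}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title{Regression under Derivative Sign Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-2em}

\begin{abstract}
Monotonicity, axial concavity, supermodularity, entire monotonicity and total concavity all prescribe the signs of certain partial derivatives. Rates of convergence for such constraints have so far been derived case by case. This paper treats every choice of derivatives and signs, in every dimension. One number $\rho$, computed by linear programming, determines the worst-case risk of the tuning-free least squares estimator over lattice designs. Up to logarithmic factors, this risk is $n^{-2\rho/(2\rho+1)}$ if $\rho \ge 1/2$ and $n^{-\rho}$ otherwise. The same upper bounds hold for bounded least squares in random design. The first rate is always minimax. For $\rho<1/2$, we find the minimax rate for a large family of symmetric constraints, including all those of order at most two. For example, axially concave regression in $d \ge 5$ dimensions has minimax rate $n^{-3/(d+2)}$, which least squares fails to attain. As a consequence, we identify exactly which sign constraints retain the univariate rate in all dimensions.
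\end{abstract}

\section{Introduction}

We begin with a single covariate. The two classical shape constraints, monotonicity and concavity, fix the sign of the first and of the second derivative. In both cases least squares needs no tuning, and its risk on $n$ equally spaced points has the minimax order: $n^{-2/3}$ under monotonicity and $n^{-4/5}$ under concavity (see \cite{GS18}).

With $d$ covariates there are many more derivatives to choose from, and the choice matters. Fixing the signs of the $d$ first derivatives gives isotonic regression, whose rate is $n^{-1/d}$ for $d \ge 2$ \cite{CGS18,HWCS19}. Fixing the signs of all mixed derivatives of order at most one in each variable gives entirely monotonic regression, whose rate is $n^{-2/3}$ \cite{FGS21}. \citet{KG25} recently introduced totally concave regression, which requires
\begin{equation}\label{tc}
\partial^p f := \frac{\partial^{p_1+\dots+p_d} f}{\partial x_1^{p_1}\cdots\partial x_d^{p_d}} \le 0 \qquad \text{whenever } \max_k p_k = 2,
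\end{equation}
and proved the rate $n^{-4/5}$. Here and below, rates are quoted up to logarithmic factors. They explained this rate informally by the exponentially large number of constraints in \eqref{tc} and their high order. They also pointed out that axial concavity, the much weaker requirement $\partial_k^2 f \le 0$ for all $k$, has hardly been studied.

These results leave the basic question open: given a list of derivatives and signs, how well can the regression function be estimated, and how well does least squares do? Our goal is to answer this question in general. We attach to each list an \textit{index} $\rho$ (Definition \ref{def:index}) and prove the following.
\begin{enumerate}
\item For every list, the worst-case risk of the least squares estimator (LSE) over lattice designs is $n^{-\gamma}$, where
\begin{equation}\label{gamma}
\gamma := \min\Big\{\frac{2\rho}{2\rho+1},\ \rho\Big\}.
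\end{equation}
At piecewise flat functions the LSE adapts, with rate $n^{-\min(1,2\rho)}$. The bounded LSE has risk at most $n^{-\gamma}$ in random design.
\item If $\rho \ge 1/2$, the LSE is minimax optimal. If $\rho<1/2$, the minimax rate is not a function of $\rho$, and it can even depend on the signs. We determine it for all symmetric constraints whose signs depend only on the total order, and for all symmetric constraints of order at most two.
\item Among symmetric constraints with $\rho<1/2$, the LSE is optimal only when the hardest part of the problem is plain isotonic regression.
\item If the order in each variable is at most two, the rate $n^{-4/5}$ is attainable if and only if the signs of $2^d-1$ particular derivatives are fixed. The signs themselves are arbitrary.
\end{enumerate}
Table \ref{tab} gives examples. To our knowledge, its last five rows are new, apart from low-dimensional cases.

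Section \ref{defs} defines sign constraints and their index, and Section \ref{lse} introduces the estimators. Section \ref{rates} contains the risk bounds, and Section \ref{curse} applies them to the curse of dimensionality. Section \ref{relations} discusses earlier work and what remains open. All proofs are in Appendix \ref{proofs}.

\section{Sign Constraints: Definitions and Examples}\label{defs}

\subsection{Definition by Divided Differences}

For $p \in \R^d_{\ge 0}$, write $|p|=\sum_k p_k$ and $\supp p=\{k:p_k>0\}$. Let $e_k$ be the $k$th basis vector and $\ind_S=\sum_{k\in S}e_k$. Following Popoviciu's definition of total concavity (see \cite{KG25}), we use divided differences, so that no smoothness is assumed.

\begin{definition}[Sign constraint]
A sign constraint is a finite set $\PP\subset\Z^d_{\ge0}\setminus\{0\}$ together with signs $s_p\in\{-1,1\}$, $p\in\PP$. A real function $f$ on a product set $\prod_k\mathcal X_k\subseteq\R^d$ satisfies it if, for every $p\in\PP$ and every choice of $p_k+1$ distinct points in each $\mathcal X_k$, the tensor-product divided difference of $f$ at these points, multiplied by $s_p$, is nonnegative.
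\end{definition}

For smooth $f$ on a box, this says $s_p\partial^pf\ge0$ for all $p\in\PP$. On a lattice, it suffices to check ordinary differences of consecutive points, because every divided difference is a convex combination of those at consecutive points. We denote by $\C$ the cone of functions on $[0,1]^d$ satisfying the constraint, and set $\F=\{f\in\C:|f|\le1\}$.

\subsection{The Index}

\begin{definition}[Index]\label{def:index}
For $j\in\R^d_{\ge0}$, let
\[
h(j)=\max\{p\cdot j:\ p\in\PP,\ \supp p\subseteq\supp j\},
\]
with $h(j)=0$ if there is no such $p$. The index of $\PP$ is $\rho=\min\{h(j):|j|=1\}$. A minimizer $j$ is called a least favorable shape.
\end{definition}

The minimum exists because $h$ is lower semicontinuous, and it can be found by solving one linear program for each possible support of $j$. The signs play no role. Intuitively, a bump with side lengths $N^{-j_k}$ can be added to a strictly feasible function when its height is a small multiple of $N^{-h(j)}$, and there is room for $N$ such bumps. Constraints involving a variable outside $\supp j$ are satisfied by ignoring that variable.

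If $\PP$ contains no multiple of some $e_k$, then $\rho=0$. In that case $\C$ contains every function of $x_k$, and there is no rate to study. We therefore assume throughout that $\PP$ contains a \textit{pure} constraint $t_ke_k$ for each $k$, so that $\rho\ge1/d$.

\subsection{Examples}

If $\PP=\{t_1e_1,\dots,t_de_d\}$, then $1/\rho=\sum_k1/t_k$. If $f$ is monotone, and supermodular in the pairs of variables forming the edges of a graph, then $1/\rho$ is the maximum of $|j|$ over $j\in[0,1]^d$ with $j_a+j_b\le1$ on each edge.

We call a constraint \textit{symmetric} if $\PP$ and the signs are invariant under permutations of the variables. Averaging over permutations then gives
\begin{equation}\label{alpha}
\rho=\min_{1\le m\le d}\frac{\alpha_m}{m},\qquad\text{where}\quad \alpha_m:=\max\{|p|:\ p\in\PP,\ |\supp p|\le m\}.
\end{equation}
All constraints in Table \ref{tab} are symmetric. In its last row, $u$-wise total concavity means that \eqref{tc} is imposed only when $|\supp p|\le u$, where $1\le u\le d$. It runs from axial concavity ($u=1$) to total concavity ($u=d$).

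\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{lccc}
\hline
Constraint ($d\ge2$) & $\rho$ & Least squares & Minimax\\
\hline
Isotonic & $1/d$ & $1/d$ & $1/d$\\
Entirely monotone & $1$ & $2/3$ & $2/3$\\
Totally concave & $2$ & $4/5$ & $4/5$\\
Axially concave & $2/d$ & $\min\{\frac4{d+4},\frac2d\}$ & $\min\{\frac4{d+4},\frac3{d+2}\}$\\
Isotonic and supermodular & $2/d$ & $\min\{\frac4{d+4},\frac2d\}$ & $\min\{\frac4{d+4},\frac3{d+2}\}$\\
Axially concave and submodular & $2/d$ & $\min\{\frac4{d+4},\frac2d\}$ & $\min\{\frac4{d+4},\frac3{d+2}\}$\\
Axially concave and supermodular & $2/d$ & $\min\{\frac4{d+4},\frac2d\}$ & $\frac4{d+4}$\\
$u$-wise totally concave & $2u/d$ & $\min\{\frac{4u}{d+4u},\frac{2u}d\}$ & $\min\{\frac{4u}{d+4u},\frac{4u-1}{d+4u-2}\}$\\
\hline
\end{tabular}
\caption{An entry $\beta$ in the last two columns means worst-case risk $n^{-\beta}$ over $\F$ on the cubic lattice, up to logarithmic factors. The last column also holds for uniform random design.}
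\label{tab}
\end{table}

\section{Least Squares Estimators}\label{lse}

We observe $y_i=f^*(x^{(i)})+\xi_i$ for $i=1,\dots,n$, where the $\xi_i$ are i.i.d.\ $N(0,\sigma^2)$ and independent of the design. We write $\|f\|_n^2=n^{-1}\sum_if(x^{(i)})^2$.

In the fixed design setting, the design points form a lattice
\begin{equation}\label{lattice}
\prod_{k=1}^d\Big\{0,\frac1{n_k},\dots,\frac{n_k-1}{n_k}\Big\},\qquad n_k\ge1,\quad n=n_1\cdots n_d.
\end{equation}
Let $\C_n\subseteq\R^n$ be the cone of functions on this lattice that satisfy the constraint. The LSE is
\[
\hat f=\argmin_{f\in\C_n}\sum_{i=1}^n\big(y_i-f(x^{(i)})\big)^2.
\]
It solves a quadratic program with at most $n|\PP|$ constraints and has no tuning parameter. For total concavity, it gives the fitted values of the estimator in \cite{KG25} with interactions of all orders. We say that a sequence of lattices \textit{has shape $j$} if $n_k\asymp n^{j_k}$ for $k\in\supp j$ and $n_k=1$ otherwise.

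In the random design setting, the $x^{(i)}$ are i.i.d.\ with a density $\pi\le\Lambda$ on $[0,1]^d$, and the loss is $\|f-f^*\|_\pi^2=\int(f-f^*)^2\pi$. Here we study the bounded LSE $\hat f_{\F}$, any measurable choice of a least squares minimizer over $\F$. Minimizers exist because $\F$ is compact under pointwise convergence.

\section{Theoretical Results}\label{rates}

We write $a\preceq b$, or $b\succeq a$, if $a\le C(\log en)^Cb$. The constant $C$ depends only on $d$ and $\PP$ in Theorems \ref{upper} and \ref{oracle}. Elsewhere it may also depend on $\sigma$, on $\Lambda$, and on the constants in the shape of the lattice.

\subsection{Fixed Design}

\begin{theorem}\label{upper}
For every sign constraint, every lattice \eqref{lattice} and every $f^*\in\C_n$, with $V=\|f^*\|_n$,
\[
\E\|\hat f-f^*\|_n^2\preceq
\begin{cases}
V^{2/(2\rho+1)}(\sigma^2/n)^{2\rho/(2\rho+1)}+\sigma^2/n & \text{if }\rho\ge1/2,\\
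\sigma Vn^{-\rho}+\sigma^2n^{-2\rho} & \text{if }\rho<1/2.
\end{cases}
\]
In particular, the risk is $\preceq n^{-\gamma}$ uniformly over $f^*\in\F$, for fixed $\sigma$.
\end{theorem}

The bound involves only the empirical norm of $f^*$, and no norm of its derivatives. The next result shows that the exponent cannot be improved for any constraint.

\begin{theorem}\label{lower}
For every sign constraint, on lattices of a least favorable shape,
\[
\sup_{f^*\in\F}\E\|\hat f-f^*\|_n^2\succeq n^{-\gamma}\qquad\text{for all large }n.
\]
\end{theorem}

The LSE also adapts. For $f\in\C_n$, let $N(f)$ be the smallest size of a partition of the lattice into rectangles on each of which all differences of $f$ of orders $p\in\PP$ vanish. Under axial or total concavity, for instance, this means that $f$ is multi-affine on each rectangle.

\begin{theorem}\label{oracle}
For every sign constraint, every lattice and every function $f^*$,
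\[
\E\|\hat f-f^*\|_n^2\le\inf_{f\in\C_n}\Big\{\|f-f^*\|_n^2+C\sigma^2(\log en)^C\Big(\frac{N(f)}n\Big)^{\min(1,2\rho)}\Big\}.
\]
\end{theorem}

\subsection{Random Design}

\begin{theorem}\label{random}
For every sign constraint and every density $\pi\le\Lambda$, $\ \sup_{f^*\in\F}\E\|\hat f_\F-f^*\|_\pi^2\preceq n^{-\gamma}$.
\end{theorem}

When $\rho\le1$, bounds on the integrals of the constrained derivatives are not enough to control a function at random points. The proof uses the signs a second time, in a pointwise approximation result (Lemma \ref{majorant}). That result also determines the bracketing entropy.

\begin{proposition}\label{bracket}
For every sign constraint and all small $\epsilon>0$,
\[
c\,\epsilon^{-1/\rho}\le\log N_{[\,]}(\epsilon,\F,L^1[0,1]^d)\le C\epsilon^{-1/\rho}\log^C(1/\epsilon).
\]
\end{proposition}

\subsection{Minimax Rates}

Let $\M_n$ be the minimax risk over $\F$ for the design and loss at hand.

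\begin{theorem}\label{minimax}
Consider any sign constraint.
\begin{enumerate}
\item[(a)] For uniform random design, and for lattices of a least favorable shape, $\M_n\ge c\,n^{-2\rho/(2\rho+1)}$. Hence least squares attains the minimax exponent whenever $\rho\ge1/2$.
\item[(b)] Suppose that $\rho<1/2$ and that every variable has a pure constraint of order at least two. Then $\M_n\preceq n^{-(d\rho+1)/(d+2)}$ for all designs in Section \ref{lse}. This exponent is strictly larger than $\gamma=\rho$.
\end{enumerate}
\end{theorem}

For symmetric constraints we can say more. With $\alpha_m$ as in \eqref{alpha}, define
\begin{equation}\label{beta}
\beta=\min_{1\le m\le d}\ \min\Big\{\frac{2\alpha_m}{m+2\alpha_m},\ \frac{2\alpha_m-1}{m+2\alpha_m-2}\Big\}.
\end{equation}
The second fraction is the smaller one exactly when $m>2\alpha_m$.

\begin{theorem}\label{symmetric}
Consider a symmetric sign constraint.
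\begin{enumerate}
\item[(a)] For all designs in Section \ref{lse}, $\M_n\preceq n^{-\beta}$.
\item[(b)] Let $m$ attain the minimum in \eqref{beta}. Suppose that all $p\in\PP$ with $|p|=\alpha_m$ and $|\supp p|\le m$ have the same sign. Then $\M_n\ge c\,n^{-\beta}$ for uniform random design and for lattices of shape $\ind_{\{1,\dots,m\}}/m$.
\item[(c)] Suppose that $|p|\le2$ for all $p\in\PP$, and that $\PP$ contains $2e_1$ and $e_1+e_2$ with opposite signs. Then $\M_n\preceq n^{-4/(d+4)}$ for all designs in Section \ref{lse}, matching Theorem \ref{minimax}(a).
\end{enumerate}
\end{theorem}

Parts (b) and (c) together cover all symmetric constraints on the gradient and the Hessian. The second fraction in \eqref{beta} comes from functions with a crease along a diagonal hyperplane, near which the constraints allow unusually tall bumps. Under (c), no such crease is possible.

For $d\ge5$, axial concavity is thus strictly harder than ordinary concavity, whose minimax rate on the cube is $n^{-4/(d+4)}$ \cite{HW16}. Adding supermodularity restores the rate $n^{-4/(d+4)}$, while adding submodularity gains nothing. Least squares has worst-case risk $n^{-2/d}$ in all three of these sign-constrained models.

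\begin{corollary}\label{dichotomy}
For a symmetric constraint, the LSE attains the minimax exponent (in the worst case over lattices) if and only if $\rho\ge1/2$ or the minimum in \eqref{alpha} is attained at some $m$ with $\alpha_m=1$.
\end{corollary}

\section{Avoiding the Curse of Dimensionality}\label{curse}

Let $r$ be the largest entry of any $p\in\PP$. Then $\rho\le r$, so the univariate rate $n^{-2r/(2r+1)}$ is the best one can hope for.

\begin{corollary}\label{cursefree}
\begin{enumerate}
\item[(a)] The rate $n^{-2r/(2r+1)}$ is attainable up to logarithmic factors, for all designs in Section \ref{lse}, if and only if $r\ind_S\in\PP$ for every nonempty $S\subseteq\{1,\dots,d\}$. In that case least squares attains it, whatever the signs are.
\item[(b)] Every sign constraint has $|\PP|\ge2^{\rho d/(2r)-1}$ and $\max_{p\in\PP}|p|\ge\rho d$.
\end{enumerate}
\end{corollary}

By Theorem \ref{minimax}(a), the minimax exponent can stay bounded away from zero as $d$ grows only if $\rho$ does. Part (b) therefore turns the intuition in \cite{KG25} into a necessary condition: for fixed $r$, one needs exponentially many constraints, and a total order proportional to $d$.

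Part (a) shows that $2^d-1$ of the $3^d-2^d$ inequalities in \eqref{tc} are necessary and sufficient for the rate $n^{-4/5}$. It also yields new models with this rate. Consider
\[
(-1)^{|S|}\,\partial^{2\ind_S}f\ge0\qquad\text{for all nonempty }S.
\]
This cone contains all additive concave functions and all products $\prod_kf_k(x_k)$ of nonnegative concave functions, and hence all sums of these. In particular, it contains the Cobb--Douglas functions $\prod_kx_k^{a_k}$ with $0<a_k<1$, which are not totally concave for $d\ge2$.

\section{Relations to Earlier Work}\label{relations}

Theorems \ref{upper} and \ref{oracle} recover the polynomial rates for isotonic \cite{CGS18,HWCS19}, entirely monotonic \cite{FGS21} and totally concave \cite{KG25} regression. Those papers obtain better logarithmic factors in their special cases. Bivariate supermodular regression was studied in \cite{HMRR20}. Proposition \ref{bracket} extends, up to logarithms, the bounds for monotone functions \cite{GW07} and for distribution functions \cite{Gao13}. Our dyadic treatment of the boundary follows \cite{KG25}.

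The closest results on the failure of least squares concern ordinary concavity, which is not a sign constraint when $d\ge2$. \citet{KGGS24} showed that the LSE has worst-case risk $n^{-2/d}$ for $d\ge5$; see \cite{Wang26,CZ26} for recent refinements. We borrow from them the idea of a true function that is mostly flat but close to a strictly feasible one. Their piecewise affine construction is not available for general signs, so we flatten a single derivative by a plane wave.

Linear programs like that in Definition \ref{def:index} are classical in the approximation of functions with several bounded derivatives (see \cite{DTU18}). \citet{SWHT24} found the same transition at $1/2$ for trend filtering, where pure derivatives are bounded in $L^1$. For their classes the rate $n^{-\rho}$ is minimax when $\rho<1/2$, whereas Theorem \ref{symmetric} shows that sign constraints usually permit a faster rate. We use a projection argument from \cite{WSST16} and the offset symmetrization of \cite{LRS15}. The identity behind Theorem \ref{symmetric}(c) is a discrete form of the fact, familiar from compensated compactness, that Hessian minors are divergences.

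Three questions are left open. We do not track the powers of $\log n$, which are delicate already for mixed smoothness classes \cite{BNU26}. For $\rho<1/2$, our lower bound on the risk of the LSE is for lattices only. Finally, for constraints with $\rho<1/2$ outside Theorem \ref{symmetric}(b) and (c), we only bound the minimax exponent, which always lies between $\rho$ and $2\rho/(2\rho+1)$.

\begin{thebibliography}{99}
\small
\bibitem[Bellec(2018)]{Bellec18} P.~C. Bellec. Sharp oracle inequalities for least squares estimators in shape restricted regression. \textit{Ann. Statist.} 46, 2018.
\bibitem[Bilyk et~al.(2026)]{BNU26} D.~Bilyk, S.~Neumayer and T.~Ullrich. The small ball problem for the Brownian sheet: sharp bounds via entropy numbers in $L_\infty$. arXiv:2611.09495, 2026.
\bibitem[Chatterjee et~al.(2018)]{CGS18} S.~Chatterjee, A.~Guntuboyina and B.~Sen. On matrix estimation under monotonicity constraints. \textit{Bernoulli} 24, 2018.
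\bibitem[Cheng and Zhang(2026)]{CZ26} Z.~Cheng and Z.~Zhang. On the risk of convex least squares at a fixed strongly convex function. arXiv:2612.45956, 2026.
\bibitem[D\~ung et~al.(2018)]{DTU18} D.~D\~ung, V.~Temlyakov and T.~Ullrich. \textit{Hyperbolic Cross Approximation}. Birkh\"auser, 2018.
\bibitem[Fang et~al.(2021)]{FGS21} B.~Fang, A.~Guntuboyina and B.~Sen. Multivariate extensions of isotonic regression and total variation denoising via entire monotonicity and Hardy--Krause variation. \textit{Ann. Statist.} 49, 2021.
\bibitem[Gao(2013)]{Gao13} F.~Gao. Bracketing entropy of high dimensional distributions. In \textit{High Dimensional Probability VI}, Birkh\"auser, 2013.
\bibitem[Gao and Wellner(2007)]{GW07} F.~Gao and J.~A. Wellner. Entropy estimate for high-dimensional monotonic functions. \textit{J. Multivariate Anal.} 98, 2007.
\bibitem[Guntuboyina and Sen(2018)]{GS18} A.~Guntuboyina and B.~Sen. Nonparametric shape-restricted regression. \textit{Statist. Sci.} 33, 2018.
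\bibitem[Han et~al.(2019)]{HWCS19} Q.~Han, T.~Wang, S.~Chatterjee and R.~J. Samworth. Isotonic regression in general dimensions. \textit{Ann. Statist.} 47, 2019.
\bibitem[Han and Wellner(2016)]{HW16} Q.~Han and J.~A. Wellner. Multivariate convex regression: global risk bounds and adaptation. arXiv:1601.06844, 2016.
\bibitem[H\"utter et~al.(2020)]{HMRR20} J.-C. H\"utter, C.~Mao, P.~Rigollet and E.~Robeva. Estimation of Monge matrices. \textit{Bernoulli} 26, 2020.
\bibitem[Ki and Guntuboyina(2025)]{KG25} D.~Ki and A.~Guntuboyina. Totally concave regression. arXiv:2501.04360, 2025.
\bibitem[Kur et~al.(2024)]{KGGS24} G.~Kur, F.~Gao, A.~Guntuboyina and B.~Sen. Convex regression in multidimensions: suboptimality of least squares estimators. \textit{Ann. Statist.} 52, 2024.
\bibitem[Liang et~al.(2015)]{LRS15} T.~Liang, A.~Rakhlin and K.~Sridharan. Learning with square loss: localization through offset Rademacher complexity. In \textit{Proc. COLT}, 2015.
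\bibitem[Meir and Zhang(2003)]{MZ03} R.~Meir and T.~Zhang. Generalization error bounds for Bayesian mixture algorithms. \textit{J. Mach. Learn. Res.} 4, 2003.
\bibitem[Sadhanala et~al.(2024)]{SWHT24} V.~Sadhanala, Y.-X. Wang, A.~J. Hu and R.~J. Tibshirani. Multivariate trend filtering for lattice data. \textit{Ann. Statist.} 52, 2024.
\bibitem[Tsybakov(2009)]{Tsy09} A.~B. Tsybakov. \textit{Introduction to Nonparametric Estimation}. Springer, 2009.
\bibitem[Wang(2026)]{Wang26} Wang. Risk and bias of least squares in convex and Lipschitz regression. arXiv:2612.35456, 2026.
\bibitem[Wang et~al.(2016)]{WSST16} Y.-X. Wang, J.~Sharpnack, A.~J. Smola and R.~J. Tibshirani. Trend filtering on graphs. \textit{J. Mach. Learn. Res.} 17, 2016.
\end{thebibliography}

\appendix

\section{Proofs}\label{proofs}

The constants $c$ and $C$ may change from line to line. We identify a function with its vector of values at the design points, and write $\langle\cdot,\cdot\rangle$, $\|\cdot\|_1$ and $\|\cdot\|_2$ for the unnormalized inner product and norms. Lemmas are stated where they are needed and proved in Appendix \ref{pf:lemmas}.

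\subsection{A Multiscale Expansion}\label{pf:setup}

\noindent\textbf{Notation.} A \textit{level} is a vector $l\in\Z^d_{\ge0}$, and its \textit{nodes} are the points of $\prod_k2^{-l_k}\Z$. Let $\Delta_l^b$ be the forward difference of order $b_k$ and step $2^{-l_k}$ in each variable $k$. A node $z$ of level $l$ is \textit{near} $x$ if $|z_k-x_k|\le A2^{-l_k}$ for all $k$. Define
\[
D_{b,l}g(x)=\sum_{z\text{ near }x}|\Delta_l^bg(z)|.
\]
Like $C$, the constant $A$ may be larger on the right-hand side of an inequality than on the left. It is enlarged a number of times that depends only on $d$ and $\PP$. Thus we only use nodes within a fixed distance of $[0,1]^d$, and sums over $z$ refer to such nodes. We fix an integer $K\ge r+3$ so that all points used lie in $[-K/2,K/2]^d$.

Let $\G$ be the class of functions on $[-K,K]^d$ that satisfy the constraint and are bounded by one. Except for Lemma \ref{majorant}, the statements about $\G$ below also apply, with the same proofs, to functions given only on the nodes of some level $\bar l$, provided that only levels $l\le\bar l$ are used.

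\begin{lemma}\label{basic}
Let $g\in\G$, $p\in\PP$ and $P=\supp p$.
\begin{enumerate}
\item[(a)] If $l'\le l$ and $l'_k=l_k$ for $k\notin P$, then $|\Delta_l^pg(z)|\le2^{-(p-\ind_P)\cdot(l-l')}D_{p,l'}g(z)$ at each node $z$ of level $l$.
\item[(b)] With the coordinates outside $P$ fixed, $\sum_{z_P}|\Delta_l^pg(z)|\le C2^{|l_P|-p\cdot l}$. Hence $\sum_z|\Delta_l^pg(z)|\le C2^{|l|-p\cdot l}$.
\item[(c)] Suppose that a function $G$ satisfies a pure constraint of order $t_k\in\{1,\dots,r\}$ in each of its variables. On any box of bounded size,
\[
|G|\le C\sum_z|G(z)|\qquad\text{and}\qquad|G-G_0|\le C\sum_k\sum_z|\Delta_0^{t_ke_k}G(z)|,
\]
for some polynomial $G_0$ of degree less than $t_k$ in each $x_k$. The sums are over the integer points within sup-norm distance $r+1$ of the box.
\end{enumerate}
\end{lemma}

\noindent\textbf{The expansion.} In one variable, fix a smooth $\chi$ supported in $(-1,1)$ with $\sum_{z\in\Z}\chi(x-z)=1$. Let $I_0g(x)=\sum_z\chi(x-z)L_zg(x)$, where $L_zg$ is the polynomial of degree less than $r$ interpolating $g$ at $z,\dots,z+r-1$. Then $I_0$ interpolates at the integers and reproduces polynomials of degree less than $r$. Define $I_l$ by rescaling to mesh $2^{-l}$, and let $Q_0=I_0$ and $Q_l=I_l-I_{l-1}$. In $d$ variables, take tensor products. Then $I_lg=\sum_{v\le l}Q_vg$, and this function equals $g$ at the nodes of level $l$.

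In one variable, $\partial^aQ_lg(x)$ is a combination of the values of $g$ at nodes near $x$, with coefficients $O(2^{al})$. For $a\le r$, it vanishes on polynomials of degree less than $r$ if $l\ge1$, and of degree less than $a$ if $l=0$. Summation by parts in each variable therefore gives
\begin{equation}\label{expansion}
Q_lg=\sum_zc_{l,z}\psi_{l,z},\qquad c_{l,z}=\Delta_l^{r\ind_{\supp l}}g(z).
\end{equation}
Here $\psi_{l,z}$ does not depend on $g$, is bounded by $C$, and vanishes at $x$ unless $z$ is near $x$. For the same reason, for $q,b\in\PP$,
\begin{equation}\label{derivative}
|\partial^qQ_lg|\le C2^{q\cdot l}D_{b,l}g\qquad\text{if }b=q\text{ or }\supp b\subseteq\supp l.
\end{equation}
If $p\in\PP$ and $\supp p\subseteq\supp l$, then $|c_{l,z}|\le CD_{p,l}g(z)$. By Lemma \ref{basic}(b), every $g\in\G$ thus satisfies
\begin{equation}\label{ell1}
\sum_z|c_{l,z}|\le C2^{|l|-h(l)}\le C2^{(1-\rho)|l|}.
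\end{equation}
Since $I_l$ reproduces the polynomial in Lemma \ref{basic}(c), rescaling that result gives
\begin{equation}\label{remainder}
|g-I_lg|\le C\sum_kD_{t_ke_k,l}\,g.
\end{equation}

\noindent\textbf{Localization.} The constraint is preserved by translations and by positive scalings of the axes. Partition $[\epsilon,1-\epsilon]$ into $O(\log(1/\epsilon))$ intervals, each of length at most $1/(2K)$ times its distance from $\{0,1\}$. Their products are the \textit{blocks} of $[\epsilon,1-\epsilon]^d$. Mapping a block to the unit cube turns each $f\in\F$ into a member of $\G$.

On a lattice, we similarly partition each axis into $O(\log en)$ pieces. Each piece is either one of $O(1)$ exceptional points, or consists of $2^{\bar l_k}$ consecutive points with at least $2K2^{\bar l_k}$ further points on each side. A block $B$ is a product of pieces. Coordinates in which the piece is exceptional are frozen and dropped; this does not change $h$ on levels supported in the other coordinates. After rescaling, $B$ consists of the nodes of level $\bar l$ in the half-open unit cube, so $|B|=2^{|\bar l|}$.

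Let $f\in\C_n$, and let $g$ be its rescaled version for the block $B$. Apply the first bound in Lemma \ref{basic}(c) to all $|B|$ translates of the integer grid by points of $B$, and average. By the Cauchy--Schwarz inequality, $|g|\le C\|f\|_2/|B|^{1/2}$ on $[-K,K]^d$. Also, $\|\psi_{l,z}\ind_B\|_2^2\le C|B|2^{-|l|}$. Normalizing these vectors and using \eqref{ell1}, we obtain
\begin{equation}\label{dictionary}
f=\sum_{B,l}\sum_za_{B,l,z}\phi_{B,l,z},\qquad\|\phi_{B,l,z}\|_2\le1,\qquad\sum_z|a_{B,l,z}|\le C2^{(1/2-\rho)|l|}\|f\|_2.
\end{equation}
The vectors $\phi_{B,l,z}$ do not depend on $f$. There are $\preceq1$ pairs $(B,l)$. Each has $2^{|l|}\le n$ and at most $C2^{|l|}$ nodes.

\subsection{Proofs of Theorems \ref{upper} and \ref{oracle}}\label{pf:upper}

\begin{proof}[Proof of Theorem \ref{upper}]
For $J\ge0$, let $\Pi$ be the orthogonal projection onto the span of the $\phi_{B,l,z}$ with $|l|\le J$. Let $\zeta$ be the maximum of $|\langle\xi-\Pi\xi,\phi\rangle|$ over all vectors $\phi$ in \eqref{dictionary}. Then $\E\|\Pi\xi\|_2^2\preceq\sigma^22^J$ and $\E\zeta^2\preceq\sigma^2$. Put $W=2^{(1/2-\rho)J}$ if $\rho\ge1/2$, and $W=n^{1/2-\rho}$ otherwise. Since $\xi-\Pi\xi$ is orthogonal to the terms with $|l|\le J$, \eqref{dictionary} gives
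\[
|\langle\xi-\Pi\xi,f\rangle|\preceq\zeta W\|f\|_2\qquad\text{for all }f\in\C_n.
\]
Let $t=\|\hat f-f^*\|_2$. As $\hat f$ is a projection onto a convex set containing $f^*$,
\[
t^2\le\langle\xi,\hat f-f^*\rangle\preceq t\|\Pi\xi\|_2+\zeta W(t+2V\sqrt n).
\]
Therefore $\E t^2\preceq\sigma^22^J+\sigma^2W^2+\sigma WV\sqrt n$. If $\rho<1/2$, take $J=0$. Otherwise, take $2^J=1+(V\sqrt n/\sigma)^{2/(2\rho+1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{oracle}]
For a closed convex cone $T$, let $\delta(T)$ be the expected squared norm of the projection of a standard Gaussian vector onto $T$. It is monotone in $T$ and additive over products. By \cite[Corollary 2.2]{Bellec18}, for each $f\in\C_n$,
\[
\E\|\hat f-f^*\|_n^2\le\|f-f^*\|_n^2+\sigma^2\delta(T_f)/n,
\]
where $T_f$ is the tangent cone of $\C_n$ at $f$. Take a partition defining $N=N(f)$, with rectangles of sizes $\nu_1,\dots,\nu_N$. Every element of $T_f$ satisfies the constraint on each rectangle. Theorem \ref{upper} with $V=0$, followed by Jensen's inequality, gives
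\[
\delta(T_f)\preceq\sum_i\nu_i^{(1-2\rho)_+}\le N(n/N)^{(1-2\rho)_+}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{lower}}\label{pf:lower}

For $\mathcal Q\subseteq\PP$ and a sufficiently small constant $\epsilon_0>0$, the polynomial
\begin{equation}\label{slater}
f_{\mathcal Q}(x)=\sum_{b\in\mathcal Q}s_b\epsilon_0^{|b|}\frac{x^b}{b!}
\end{equation}
satisfies $|f_{\mathcal Q}|\le1/2$ and $s_b\partial^bf_{\mathcal Q}\ge c>0$ on $[0,1]^d$ for all $b\in\mathcal Q$.

For $\rho\ge1/2$, the theorem follows from Theorem \ref{minimax}(a). Assume $\rho<1/2$, and let $j$ be the least favorable shape. Variables outside $\supp j$ take one value on the lattice, and our functions will not depend on them. We may thus discard them, and assume that all $j_k>0$. Then $b\cdot j\le\rho$ for every $b\in\PP$. Put $\lambda=\log n$, and let $a_1,a_2,a_3,a_4$ be large constants, chosen in this order.

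\medskip\noindent\textbf{Step 1: The true function.}
Let $\mathcal T=\{b\in\PP:b\cdot j=\rho\}$. If $\mathcal T$ had a single element $b$, minimality of $j$ would force $b=(\rho,\dots,\rho)$, which is not an integer vector. So $\mathcal T$ has at least two elements. Choose a vertex $p$ of its convex hull and a vector $w$ with $w\cdot(p-b)\ge1$ for all other $b\in\mathcal T$. Adding a multiple of $j$ to $w$, we may assume $w\cdot p=0$. Fix also $q\in\mathcal T\setminus\{p\}$. Define frequencies
\[
\omega_k=(n^{1/2}\lambda^{1/\rho})^{j_k}\lambda^{a_3w_k}.
\]
Then $\omega^p=n^{\rho/2}\lambda$ and, for large $n$, $\omega^b\le\lambda^{-a_3}\omega^p$ for all $b\in\PP\setminus\{p\}$.

Let $\eta=\lambda^{-a_2}$. Take a smooth $1$-periodic function $\kappa\ge0$ with mean one, supported within distance $\eta$ of $\Z$, with $|\kappa^{(i)}|\le C\eta^{-i-1}$ for $i\le rd$. Let $\Phi$ be periodic with mean zero and $\Phi^{(|p|)}=\kappa-1$. Then $|\Phi|\le C$. Set
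\[
f^*(x)=f_\PP(x)+s_p\epsilon_0^{|p|}\omega^{-p}\,\Phi(\omega\cdot x).
\]
Since $p\in\mathcal T$ and all $j_k>0$, no other $b\in\PP$ satisfies $b\ge p$. Hence
\[
s_p\partial^pf^*(x)=\epsilon_0^{|p|}\kappa(\omega\cdot x)\ge0.
\]
For $b\ne p$, we have $\partial^bf^*=\partial^bf_\PP+O(\lambda^{-a_3}\eta^{-rd-1})$, and the error is $o(1)$ if $a_3$ is large. Thus $f^*\in\F$ for large $n$, and $|f^*-f_\PP|\le Cn^{-\rho/2}/\lambda$.

\medskip\noindent\textbf{Step 2: A good fit.}
Write $\Delta^b$ for differences of consecutive lattice points. For $b\in\PP$, we have $s_b\Delta^bf_\PP\ge c\prod_kn_k^{-b_k}\ge cn^{-\rho}$. Hence $f^1=f_\PP+c_1n^{-\rho}\operatorname{sign}(\xi)$ lies in $\C_n$ for a small constant $c_1$. The LSE minimizes
\[
\Gamma(f)=\|f-f^*\|_2^2-2\langle\xi,f\rangle.
\]
Now $\|f^1-f^*\|_2^2=o(n^{1-\rho})$ and $\langle\xi,f_\PP\rangle=O_p(\sqrt n)$. So $\Gamma(f^1)\le-cn^{1-\rho}$ with probability tending to one.

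Put $\delta=n^{-\rho/2}\lambda^{-a_4}$. It remains to show that, with probability tending to one,
\begin{equation}\label{nogain}
\sup\{\langle\xi,f\rangle:\ f\in\C_n,\ \|f-f^*\|_n\le\delta\}=o(n^{1-\rho}).
\end{equation}
Indeed, no such $f$ can then minimize $\Gamma$, and so $\|\hat f-f^*\|_n>\delta$.

\medskip\noindent\textbf{Step 3: Coarse levels.}
With probability tending to one, all $|\xi_i|$ and all $|\langle\xi,\phi_{B,l,z}\rangle|$ are at most $\lambda$. Work on this event, and expand $f$ from \eqref{nogain} as in \eqref{dictionary}. Note that $\|f\|_2\le2\sqrt n$. With $H=\lambda^{a_1}$, the terms with $2^{|l|}\le n/H$ contribute at most $C\lambda^CH^{-(1/2-\rho)}n^{1-\rho}$ to $\langle\xi,f\rangle$. This is $o(n^{1-\rho})$ if $a_1$ is large.

\medskip\noindent\textbf{Step 4: Fine levels.}
If $2^{|l|}>n/H$, then $2^{l_k}>n_k/H$ for every $k$. So $l$ has full support, and its nodes are at most $H$ lattice steps apart. In the original coordinates, they lie at distance at least $1/H$ from the boundary of the cube. For $b\in\{p,q\}$, the contribution of a node $z$ to $\langle\xi,f\rangle$ is therefore at most
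\[
C\lambda H^C\sum_y|\Delta^bf(y)|,
\]
where $y$ ranges over lattice points within $CH$ steps of $z$. For such $y$, $\omega\cdot(y-z)=o(\eta)$. We use $b=p$ if $\dist(\omega\cdot z,\Z)>4\eta$, and $b=q$ otherwise. The total contribution of the fine levels is then at most
\begin{equation}\label{fine}
C(\lambda H)^C\sum_{b\in\{p,q\}}\sum_y\chi_b(y)|\Delta^bf(y)|.
\end{equation}
Here $\chi_p$ and $\chi_q$ are smooth cutoffs with values in $[0,1]$, each the product of a periodic function of $\omega\cdot y$ and a function vanishing within distance $c/H$ of the boundary. They are supported where $\dist(\omega\cdot y,\Z)\ge2\eta$ and where $\dist(\omega\cdot y,\Z)\le6\eta$, respectively. Since $H\le\min_k\omega_k$, they can be chosen with $|\partial^b\chi_b|\le C\eta^{-rd}\omega^b$.

The constraint gives $|\Delta^bf|=s_b\Delta^bf^*+s_b\Delta^b(f-f^*)$. Summing by parts, and using $b\cdot j=\rho$,
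\[
\Big|\sum_y\chi_b\,\Delta^b(f-f^*)\Big|\le Cn^{-\rho}\eta^{-rd}\omega^p\cdot n\delta=C\eta^{-rd}\lambda^{1-a_4}n^{1-\rho}.
\]
Next, $\chi_p\Delta^pf^*=0$ by the choice of $\kappa$. Finally, $|\Delta^qf^*|\le Cn^{-\rho}$, and the support of $\chi_q$ contains at most $C\eta n$ lattice points. To see the latter, count along lines in the first direction, where $\omega_1\to\infty$ and $\omega_1/n_1=o(\eta)$. Thus \eqref{fine} is at most
\[
C(\lambda H)^C\big(\eta+\eta^{-rd}\lambda^{1-a_4}\big)n^{1-\rho}.
\]
Choosing $a_2$ and then $a_4$ large proves \eqref{nogain}. \qed

\subsection{Proofs of Theorem \ref{random} and Proposition \ref{bracket}}

Given $L\ge2$, put $\tau=\rho L$, and call a level $l$ \textit{light} if $h(l)\le\tau+r$. Light levels satisfy $2^{|l|}\le C2^L$, and there are at most $CL^d$ of them. The next lemma bounds the contribution of all other levels, at every point, in terms of the light ones.

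\begin{lemma}\label{majorant}
For every $g\in\G$, everywhere on $[0,1]^d$,
\[
\Big|g-\sum_{l\ \mathrm{light}}Q_lg\Big|\le CL^C\,U_g,\qquad\text{where}\quad U_g:=\sum_{v\ \mathrm{light}}\ \sum_{p\in\PP:\ p\cdot v\le\tau+r}2^{p\cdot v-\tau}D_{p,v}g.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{random}]
\textbf{Step 1: Expansion at the design points.}
With probability at least $1-n^{-2}$, every axis-parallel box $R$ contains at most $C(n|R|+\log en)$ design points. This follows by rounding boxes outward to the grid of mesh $1/n$ and applying Chernoff's inequality and a union bound. Condition on such a design.

Take $2^L=n$ (we may assume $n\ge4$), and use the blocks of $[1/n,1-1/n]^d$. Only $\preceq1$ design points lie outside them. In any block, a node of a light level $v$ is near $\preceq n2^{-|v|}$ design points. By Lemma \ref{basic}(b), the sum of $U_g$ over the design points in the block is therefore $\preceq n^{1-\rho}$. Lemma \ref{majorant} and \eqref{ell1} now show that every $f\in\F$ can be written at the design points as
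\[
f=\sum_{B,\ l\ \mathrm{light}}\sum_za_{B,l,z}\phi_{B,l,z}+e,\qquad\sum_z|a_{B,l,z}|\preceq2^{(1/2-\rho)|l|}\sqrt n,\qquad\|e\|_1\preceq1+n^{1-\rho},
\]
where $\|\phi_{B,l,z}\|_2\le1$ and these vectors do not depend on $f$.

\medskip\noindent\textbf{Step 2: The noise.}
Let $\varepsilon$ be a fixed multiple of a standard Gaussian or Rademacher vector. Define $\Pi$, $W$ and $\zeta$ as in Appendix \ref{pf:upper}, with $\varepsilon$ in place of $\xi$, and include the $n$ coordinate vectors in the maximum defining $\zeta$. For $g\in\mathcal H:=\F-f^*$,
\[
\langle\varepsilon,g\rangle-\|g\|_2^2\le\tfrac14\|\Pi\varepsilon\|_2^2+|\langle\varepsilon-\Pi\varepsilon,g\rangle|\preceq\|\Pi\varepsilon\|_2^2+\zeta\,(W\sqrt n+1+n^{1-\rho}).
\]
Choose $J$ as before, with $V=\sigma=1$. On the excluded designs, the left-hand side is still at most $\|\varepsilon\|_2^2/4$. Hence
\begin{equation}\label{offset}
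n^{-1}\,\E\sup_{g\in\mathcal H}\{\langle\varepsilon,g\rangle-\|g\|_2^2\}\preceq n^{-\gamma}.
\end{equation}
For $g=\hat f_\F-f^*$, we have $\|g\|_2^2\le4\langle\xi,g\rangle-\|g\|_2^2$. So $\E\|\hat f_\F-f^*\|_n^2\preceq n^{-\gamma}$.

\medskip\noindent\textbf{Step 3: The population loss.}
With independent Rademacher signs $\epsilon_i$, symmetrization gives
\[
\E\sup_{g\in\mathcal H}\{\|g\|_\pi^2-3\|g\|_n^2\}\le\frac2n\,\E\sup_{g\in\mathcal H}\Big\{\sum_i2\epsilon_ig(x^{(i)})^2-\|g\|_2^2\Big\}.
\]
The map $t\mapsto2t^2$ is $8$-Lipschitz on $[-2,2]$. The contraction inequality, which permits an additive term not involving the signs \cite{MZ03}, lets us replace $2\epsilon_ig^2$ by $8\epsilon_ig$. The result is bounded by \eqref{offset}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bracket}]
Take $2^{-\tau}=\epsilon$. By Lemma \ref{basic}(b), $\int_{[0,1]^d}U_g\le CL^d\epsilon$. Both $U_g$ and $\sum_{l\ \mathrm{light}}Q_lg$ are determined by the values of $g$ at $N\le CL^d\epsilon^{-1/\rho}$ nodes. They change by at most $CL^d\epsilon$ when these values are rounded to precision $\epsilon$. Lemma \ref{majorant} thus covers $\G$ by $(C/\epsilon)^N$ brackets of $L^1$ size $CL^C\epsilon$. Use these on each block of $[\epsilon,1-\epsilon]^d$, use the bracket $[-1,1]$ elsewhere, and divide $\epsilon$ by a power of $\log(1/\epsilon)$. This gives the upper bound. The lower bound follows by applying the Varshamov--Gilbert lemma \cite{Tsy09} to the family \eqref{dense} below, with $N\asymp\epsilon^{-1/\rho}$.
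\end{proof}

\subsection{Proofs of Theorems \ref{minimax} and \ref{symmetric}}

\noindent\textbf{Step 1: Lower bounds.}
We use the following consequence of Assouad's lemma \cite[Theorem 2.12]{Tsy09}. Suppose that $\varphi_1,\dots,\varphi_N$ have disjoint supports and squared norms of order $1/n$ in the loss at hand, and that $f_0+\sum_i\theta_i\varphi_i\in\F$ for all $\theta\in\{0,1\}^N$. Then $\M_n\ge cN/n$. Below, a \textit{bump} on a box is a rescaled copy of one fixed nonzero smooth function supported inside the unit cube.

For Theorem \ref{minimax}(a), let $j$ be least favorable, $S=\supp j$, and $\mathcal Q=\{p\in\PP:\supp p\subseteq S\}$. Divide $[0,1]^S$ into $\asymp N$ boxes with sides $\asymp N^{-j_k}$, and put a bump $\varphi_i$ of height $cN^{-\rho}$ on each. Then $|\partial^p\varphi_i|\le Cc$ for $p\in\mathcal Q$. For small $c$, by \eqref{slater},
\begin{equation}\label{dense}
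f_{\mathcal Q}+\sum_i\theta_i\varphi_i\in\F\qquad\text{for all }\theta.
\end{equation}
The constraints outside $\mathcal Q$ hold because these functions depend only on $x_S$. Take $N\asymp n^{1/(2\rho+1)}$. On a lattice of shape $j$, the number of points along each side of a box tends to infinity. So each bump has squared norm $\asymp N^{-2\rho-1}\asymp1/n$ for both designs, and the bound follows.

For Theorem \ref{symmetric}(b), write $\alpha=\alpha_m$ and $S=\{1,\dots,m\}$. If $m\le2\alpha$, use the same construction with $j=\ind_S/m$ and with $\alpha/m$ in place of $\rho$. Suppose that $m>2\alpha$. Let $s$ be the common sign, and let $\mathcal Q$ consist of the constraints supported in $S$ with $|p|<\alpha$. Fix a smooth compactly supported $\kappa\ge0$ that equals one on $[-m,m]$. For $\delta>0$, choose $R$ with $R^{(\alpha)}(t)=\delta^{-1}\kappa(t/\delta)$ and all lower derivatives equal to zero at the origin. These lower derivatives are $O(1)$ on $[-m,m]$. Set
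\[
f_0(x)=f_{\mathcal Q}(x)+c\,s\,R\Big(\sum_{k\in S}x_k-\frac m2\Big).
\]
For small $c$, we have $|f_0|\le3/4$, the constraints in $\mathcal Q$ hold with constant slack, and all others hold as well. The hyperplane $\sum_{k\in S}x_k=m/2$ meets $N\asymp\delta^{-(m-1)}$ grid cubes of side $\delta$ in $[0,1]^S$. On these cubes, the constraints of order $\alpha$ supported in $S$ have slack $c/\delta$. We may therefore add a bump of height $c'\delta^{\alpha-1}$ on any subset of them.

Take $\delta$ to be a large constant times $n^{-1/(m+2\alpha-2)}$. Each bump then has squared norm $\asymp\delta^{m+2\alpha-2}\asymp1/n$ for both designs. Hence $\M_n\ge cN/n\asymp n^{-(2\alpha-1)/(m+2\alpha-2)}$.

\medskip\noindent\textbf{Step 2: Upper bounds.}
We combine \eqref{ell1} with bounds on the squares of the coefficients in \eqref{expansion}.

\begin{lemma}\label{net}
Let $0<\beta<1$. Suppose that each level $l\ne0$ has a number $\varrho>0$ with $\sum_z|c_{l,z}|\le C2^{(1-\varrho)|l|}$ on $\G$, and that one of the following holds:
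\begin{enumerate}
\item[(i)] $\varrho\ge1/2$ and $\beta\le2\varrho/(2\varrho+1)$;
\item[(ii)] $\varrho<1/2$, $\ \sum_zc_{l,z}^2\le C2^{(1-\nu)|l|}$ on $\G$ for some $\nu>0$, and $\beta\le\nu/(1+2\nu-2\varrho)$.
\end{enumerate}
Then $\M_n\preceq n^{-\beta}$ for all designs in Section \ref{lse}.
\end{lemma}

\begin{lemma}\label{square}
Let the constraint be symmetric, $g\in\G$, and $m=|\supp l|>2\alpha_m$. Then
\[
\sum_zc_{l,z}^2\le C2^{(1-\nu)|l|}\qquad\text{with }\nu=(2\alpha_m-1)/m.
\]
Under the assumptions of Theorem \ref{symmetric}(c), the same bound holds with $\nu=4/m$.
\end{lemma}

For a symmetric constraint, averaging over permutations of $\supp l$ gives $h(l)\ge\alpha_m|l|/m$. So we may take $\varrho=\alpha_m/m$ in Lemma \ref{net}. The two values of $\nu$ in Lemma \ref{square} give the exponents $(2\alpha_m-1)/(m+2\alpha_m-2)$ and $4/(m+4)$. This proves Theorem \ref{symmetric}(a) and (c).

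For Theorem \ref{minimax}(b), choose $k$ with $l_k\ge|l|/d$. Apply Lemma \ref{basic}(a) to a pure constraint of order at least two in $x_k$, with $l'_k=0$. This gives $|c_{l,z}|\le C2^{-|l|/d}$. By \eqref{ell1}, Lemma \ref{net} applies with $\varrho=\rho$ and $\nu=\rho+1/d$. \qed

\subsection{Proofs of the Corollaries}

\begin{proof}[Proof of Corollary \ref{dichotomy}]
Theorem \ref{minimax}(a) covers $\rho\ge1/2$, so let $\rho<1/2$. The $m$th term in \eqref{beta} is at least $1/2$ if $m\le2\alpha_m$. Otherwise, it exceeds $\alpha_m/m$ by
\[
\frac{(\alpha_m-1)(m-2\alpha_m)}{m(m+2\alpha_m-2)}.
\]
Thus $\beta=\rho$ if some minimizer in \eqref{alpha} has $\alpha_m=1$, and $\beta>\rho$ if not. In the first case, the sign condition of Theorem \ref{symmetric}(b) holds at that $m$ by symmetry. In the second, apply Theorems \ref{lower} and \ref{symmetric}(a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cursefree}]
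Taking $j=\ind_S/|S|$ shows that every nonempty $S$ contains the support of some $p\in\PP$ with $|p|\ge\rho|S|$. If $\rho=r$, this forces $p=r\ind_S$. Conversely, if all these vectors lie in $\PP$, then $h(j)=r|j|$. Part (a) now follows from Theorems \ref{upper}, \ref{random} and \ref{minimax}(a).

For (b), the bound on the order is the case $S=\{1,\dots,d\}$. A uniformly random subset $S$ has $|S|\ge d/2$ with probability at least $1/2$, and then it contains a support of size at least $\rho d/(2r)$. Any given support of this size lies in $S$ with probability at most $2^{-\rho d/(2r)}$. A union bound finishes the proof.
\end{proof}

\subsection{Proofs of the Lemmas}\label{pf:lemmas}

\begin{proof}[Proof of Lemma \ref{basic}]
In one variable, let $T$ be the shift by one fine step. For integers $M,a\ge1$,
\[
(T^M-1)^a=(1+T+\dots+T^{M-1})^a(T-1)^a.
\]
The first factor on the right has nonnegative coefficients, and those in each residue class modulo $M$ sum to $M^{a-1}$. Apply this in each variable of $P$, keeping the other variables fixed. Then sum over the nodes $z'$ of level $l'$ near a given cell $R$ of that level. Since all $\Delta_l^pg(z)$ have the same sign,
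\[
2^{(p-\ind_P)\cdot(l-l')}\sum_{z\in R}|\Delta_l^pg(z)|\le\sum_{z'}|\Delta_{l'}^pg(z')|.
\]
This gives (a), and the case $l'_P=0$ gives (b).

For (c), consider one variable and a constraint of order $t$. The error of polynomial interpolation at $z_1,\dots,z_t$ is $\prod_i(x-z_i)$ times a divided difference of order $t$. For $x\in(0,1)$, this product has opposite signs for the node sets $\{0,\dots,t-1\}$ and $\{1,\dots,t\}$. So $G(x)$ lies between the two interpolants, and $|G(x)|\le C\sum_{z=0}^t|G(z)|$. Applying this in each variable in turn gives the first bound.

For the second, let $G_0$ interpolate $G$ on the first $t_k$ of these integers in each variable. Then $G-G_0$ satisfies the same pure constraints. Its values at the other integer points are determined linearly by the differences $\Delta_0^{t_ke_k}G$. Apply the first bound to $G-G_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{majorant}]
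Let $M=\lceil\tau\rceil+r+1$, and consider levels in $\{0,\dots,M\}^d$. Because of the pure constraints, these include all light levels. We claim that
\begin{equation}\label{heavy}
D_{q,l}g\le CL^CU_g\qquad\text{whenever }q\in\PP\text{ and }q\cdot l>\tau+r.
\end{equation}
This proves the lemma. Indeed, if $l$ is not light, then $|Q_lg|\le CD_{q,l}g$ for such a $q$. The remainder $g-I_{(M,\dots,M)}g$ is bounded by terms of the same kind, by \eqref{remainder}.

We prove \eqref{heavy} by induction on $\nu(l)=\#\{p\in\PP:p\cdot l>\tau+r\}$. Lower the coordinates of $l$ in $\supp q$, one unit at a time, to reach a level $l'$ with $\tau\le q\cdot l'\le\tau+r$. By Lemma \ref{basic}(a), $D_{q,l}g\le CD_{q,l'}g$. At the nodes of level $l'$, we have $g=\sum_{v\le l'}Q_vg$. A difference of a smooth function is an integral of the corresponding derivative, so \eqref{derivative} gives
\[
D_{q,l'}g\le C\sum_{v\le l'}2^{-q\cdot(l'-v)}D_{b(v),v}\,g.
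\]
Here each $b(v)$ may be $q$, or any element of $\PP$ supported in $\supp v$.

If $v$ is light, take $b(v)=q$. The term is then at most $2^{q\cdot v-\tau}D_{q,v}g\le U_g$. If $v$ is not light, take $b(v)$ supported in $\supp v$ with $b(v)\cdot v>\tau+r$. The term is then at most $D_{b(v),v}g$. Since $v\le l$ and $q\cdot v\le\tau+r<q\cdot l$, we have $1\le\nu(v)<\nu(l)$. So this case does not arise when $\nu(l)=1$, and otherwise the induction hypothesis applies.

The induction has at most $|\PP|$ steps. Each costs a factor $C(M+1)^d$ and enlarges $A$ by a bounded amount. This proves \eqref{heavy}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{net}]
On a lattice, use the exact expansion on each block. In random design, use the blocks of $[1/n,1-1/n]^d$ and the levels with all $l_k\le\lceil\log_2n\rceil$. What is omitted is bounded, and has integral $\preceq1/n$ in absolute value by \eqref{remainder} and Lemma \ref{basic}(b). So its squared norm is $\preceq1/n$.

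In both cases there are $\preceq1$ pairs $(B,l)$. For each, put $\theta_z=2^{-|l|/2}c_{l,z}$. The norm of $\sum_zc_{l,z}\psi_{l,z}\ind_B$, in the loss at hand, is at most $C\|\theta\|_2$ for arbitrary coefficients. Keeping the $N$ largest entries of $\theta$ leaves a squared error of at most $\|\theta\|_1^2/N$. To reach squared error $Cn^{-\beta}$, it therefore suffices to keep
\[
N\le C\big(1+\min\{2^{|l|},\ n^\beta2^{(1-2\varrho)|l|}\}\big)
\]
entries. In case (i), this is at most $Cn^{\beta/(2\varrho)}\le Cn^{1-\beta}$. In case (ii), no entries are needed unless $2^{\nu|l|}\le n^\beta$, and then $N\le Cn^{\beta+\beta(1-2\varrho)/\nu}\le Cn^{1-\beta}$.

The coefficients $c_{l,z}$ are bounded, and each level has at most $Cn^d$ nodes. Round the retained coefficients to precision $1/n$, and truncate the resulting functions to $[-1,1]$. We obtain a finite class $\mathcal N$ with $\log|\mathcal N|\preceq n^{1-\beta}$ that approximates every $f^*\in\F$ with squared error $\preceq n^{-\beta}$. By the standard oracle inequality for finite classes, least squares over $\mathcal N$ has risk at most a constant times
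\[
\min_{f\in\mathcal N}\|f-f^*\|^2+\frac{\log(e|\mathcal N|)}n.
\]
(In fixed design this is a Gaussian union bound. In random design one also applies Bernstein's inequality to the bounded functions $(f-f^*)^2$.)
\end{proof}

\begin{proof}[Proof of Lemma \ref{square}]
\textbf{Step 1: Arbitrary symmetric signs.}
Let $S=\supp l$. There is a constraint of total order $\alpha_m$, and its support has at most $\alpha_m<m/2$ elements. By symmetry, we can choose two permutations $p,q\in\PP$ of it with disjoint supports in $S$. Fix $a\in\supp q$, and write
\[
t=q_a,\qquad q'=q-te_a,\qquad P=\supp p,\qquad T=\supp q'.
\]
Fix the coordinates $z_T$ and $z_{S^c}$ of a node, and regard $G=\Delta_l^{q'}g$ as a function of the variables in $S\setminus T$. By symmetry, $q'+te_k\in\PP$ for every $k\in S\setminus T$. Hence $G$ satisfies a pure constraint of order $t$ in each of its variables.

By Lemma \ref{basic}(c), $|G-G_0|\le CZ(z_T,z_{S^c})$, where $Z$ is the sum of $|\Delta_0^{te_k}G(y)|$ over $k\in S\setminus T$ and boundedly many integer points $y$. Each of these terms is a difference of $g$ of order $q'+te_k$, at the level equal to $l$ on $T$ and to zero elsewhere. Lemma \ref{basic}(b) therefore gives
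\[
\sum_{z_T}Z(z_T,z_{S^c})\le C2^{|l_T|-q'\cdot l}.
\]
The difference of order $t$ in $x_a$ annihilates $G_0$. So Lemma \ref{basic}(a), applied to $G-G_0$ in the variable $x_a$, gives
\[
|\Delta_l^qg(z)|\le C2^{-(t-1)l_a}Z(z_T,z_{S^c}).
\]
This bound does not depend on $z_P$. Now $c_{l,z}^2\le CD_{p,l}g(z)\,D_{q,l}g(z)$. Sum first over $z_P$, using Lemma \ref{basic}(b) for $p$, and then over the other coordinates:
\[
\sum_zc_{l,z}^2\le C\,2^{|l_P|-p\cdot l}\cdot2^{|l|-|l_P|-|l_T|}\cdot2^{-(t-1)l_a}\,2^{|l_T|-q'\cdot l}=C2^{|l|-(p+q-e_a)\cdot l}.
\]
We may apply any permutation of $S$ to the triple $(p,q,a)$. The average of $(p+q-e_a)\cdot l$ over these permutations is $(2\alpha_m-1)|l|/m$. This proves the first claim.

\medskip\noindent\textbf{Step 2: Opposite signs.}
Replacing $g$ by $-g$ if necessary, assume that $g$ is axially concave and supermodular. Write $\nabla_k=\Delta_l^{e_k}$ and $\delta_k=2^{-l_k}$. Concavity and boundedness give $|\nabla_kg|\le C\delta_k$. Take distinct $a,b,c\in S$, and a fixed smooth cutoff $\chi\ge0$ that equals one on the nodes involved. Then $\sum_zc_{l,z}^2$ is at most a constant times a sum of boundedly many nonnegative expressions of the form
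\[
\Sigma=\sum_z\chi\,(\nabla_a\nabla_bg)(\nabla_a\nabla_c\tilde g),
\]
where $\tilde g$ is a translate of $g$ by boundedly many steps.

Sum by parts twice, moving $\nabla_b$ to the second factor and then $\nabla_a$ to the first. Suppressing shifts by single steps, we obtain
\[
\Sigma\le\sum_z\chi\,(\nabla_a^2g)(\nabla_b\nabla_c\tilde g)+C\delta_b\sum_z|\nabla_ag|\,|\nabla_a\nabla_c\tilde g|+C\delta_a\sum_z|\nabla_ag|\,|\nabla_b\nabla_c\tilde g|.
\]
Every term of the first sum is nonpositive. By Lemma \ref{basic}(b), the other two expressions are at most $C2^{|l|}\delta_a^2\delta_b\delta_c$. Averaging over the choice of $a,b,c$ shows that we can take $2l_a+l_b+l_c\ge4|l|/m$. This proves the second claim.
\end{proof}

\end{document}
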